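# Liouville quantum field theory beyond the $\mathbf c=1$ barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** The probabilistic construction of Liouville quantum field theory requires a background charge $Q\geq2$, that is, central charge at least $25$, or matter central charge at most $1$. We show that the path integral continues through this threshold as a *positive measure*. For $Q$ in a neighbourhood of $2$, and on every closed Riemann surface, we construct a finite measure on distributions. It has the Markov property and the conformal anomaly of central charge $1+6Q^2$, depends analytically on $Q$, and is the usual Liouville measure when $Q\geq2$. For $Q<2$ the coupling constant is complex, and the three-point function is still given by the DOZZ formula. Finally, we prove that Polyakov's integral over moduli space diverges as soon as $Q<2$.

## 1. Introduction

In Polyakov's approach to two-dimensional gravity [Po], matter of central charge $\mathbf c_{\rm M}$ on a closed surface $(M,g)$ is accompanied by a random conformal factor. Its law is formally $e^{-S_L}D\varphi$, where
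$$S_L(g,\varphi)=\frac1{4\pi}\int_M\big(|d\varphi|_g^2+QK_g\varphi+4\pi\mu e^{\gamma\varphi}\big)\,{\rm dv}_g,\qquad Q=\frac\gamma2+\frac2\gamma,\quad \mathbf c_{\rm M}=25-6Q^2,$$
and $K_g$ is the scalar curvature. For $\gamma\in(0,2]$ this measure is built from the Gaussian free field (GFF) and Gaussian multiplicative chaos (GMC); see [DKRV, DRV] in genus $0$ and $1$. Guillarmou, Rhodes and Vargas [GRV] treated genus $\mathbf g\geq2$, and proved that Polyakov's integral over moduli space converges for $\mathbf c_{\rm M}\leq1$.

For $\mathbf c_{\rm M}>1$ one has $Q<2$, so $\gamma$ is a non-real number of modulus $2$. Then $e^{\gamma\varphi}$ is not a GMC measure and the action is not real. This is the $\mathbf c=1$ barrier. The DOZZ formula [KRV], the conformal bootstrap [GKRV] and the modular functor [BGKRX] have all been derived from the path integral for $Q>2$.

There is evidence that a conformal field theory exists for $Q<2$. It comes from the numerical bootstrap [RS] and from integrable lattice models, which remain unitary [FKV] and keep positive weights [BMS]. In probability, $Q<2$ has been studied as a random geometry attached to the free field [GHPR, DG, AG]. There is no bulk cosmological constant in these works, and the free field carries no locally finite area measure in this range [BGS]. To our knowledge, no interacting path integral on a closed surface has been constructed for any $Q\in(0,2)$.

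**Liouville quantum field theory for $Q<2$.** Let $z_1,\dots,z_n\in M$ be distinct points with weights satisfying
$$|\alpha_j|\leq\tfrac9{10}Q,\qquad \sum_j\alpha_j>Q\chi(M).\tag{1.1}$$
In genus $\mathbf g\geq2$ one may take $n=0$. Set $\Delta_j=\frac{\alpha_j}2(Q-\frac{\alpha_j}2)$.

**Theorem 1.1 (LQFT beyond the barrier).** *There is $\epsilon_0>0$, independent of $M$, $g$ and the insertions, with the following property. For $|Q-2|<\epsilon_0$ there are finite, nonzero, positive measures $F\mapsto\Pi_Q^{\mathbf z,\alpha}(g,F)$ on $\mathcal D'(M)$ such that:*

1. *For $Q\geq2$, $\Pi_Q^{\mathbf z,\alpha}$ is the Liouville measure of [DKRV, DRV, GRV], for a cosmological constant $\mu(Q)>0$.*
2. *If the ratios $\alpha_j/Q$ and $u\in C^\infty(M)$ are fixed, then $Q\mapsto\Pi_Q^{\mathbf z,\alpha}(g,e^{i\varphi(u)/Q})$ is real analytic. Thus 1 and 2 determine the measures.*
3. *The measures are covariant under orientation preserving diffeomorphisms, and for $\omega\in C^\infty(M)$*
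$$\Pi_Q^{\mathbf z,\alpha}(e^\omega g,F)=\Pi_Q^{\mathbf z,\alpha}\big(g,F(\cdot-\tfrac Q2\omega)\big)\exp\Big(\frac{1+6Q^2}{96\pi}\int_M(|d\omega|_g^2+2K_g\omega){\rm dv}_g-\sum_j\Delta_j\omega(z_j)\Big).$$
4. *There is a probability kernel $\mathbf P_Q$, depending only on $Q$, with the following Markov property. Let $f:2\mathbb D\to M\setminus\{z_j\}$ be a holomorphic embedding with $f^*g=e^\omega|dz|^2$. Given $\varphi$ outside $f(\overline{\mathbb D})$, the law of $\varphi\circ f+\frac Q2\omega$ on $\mathbb D$ is $\mathbf P_Q(h,\cdot)$, where $h$ is the harmonic extension of its boundary values.*

For $0<\operatorname{Re}z<Q$ define
$$\log\Upsilon_Q(z)=\int_0^\infty\Big[(\tfrac Q2-z)^2e^{-t}-\frac{2\sinh^2((\frac Q2-z)\frac t2)}{\cosh\frac{Qt}2-\cosh\frac{t\sqrt{Q^2-4}}2}\Big]\frac{dt}t .$$

**Theorem 1.2 (DOZZ formula).** *Let $M$ be the unit sphere with chordal distances $d_{jk}$, and let $n=3$. Put $\bar\alpha=\sum\alpha_j$ and $\gamma=Q-\sqrt{Q^2-4}$. For $|Q-2|<\epsilon_0$,*
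$$\Pi^{\mathbf z,\alpha}_Q(g,1)=e^{a+bQ^2}\prod_{j<k}d_{jk}^{\,2(\Delta_l-\Delta_j-\Delta_k)}\;\frac{\Upsilon_Q(\gamma/2)\prod_j\Upsilon_Q(\alpha_j)}{\Upsilon_Q(\frac{\bar\alpha}2-Q)\prod_j\Upsilon_Q(\frac{\bar\alpha}2-\alpha_j)},$$
*where $\{j,k,l\}=\{1,2,3\}$ and $a,b$ are absolute constants coming from the round metric.*

**Polyakov's partition function.** By Theorem 1.1, the integrand of
$$Z_{\rm LQG}=\int_{\mathcal M_{\mathbf g}}\det(P_{g_\tau}^*P_{g_\tau})^{1/2}\Big(\frac{\det{}'\Delta_{g_\tau}}{{\rm Vol}_{g_\tau}(M)}\Big)^{-\mathbf c_{\rm M}/2}\Pi_Q(g_\tau,1)\,d\tau\tag{1.2}$$
is finite and positive for $\mathbf c_{\rm M}$ slightly larger than $1$, and its conformal anomalies cancel. Here $g_\tau$ is hyperbolic, $P_g$ is the ghost operator and $d\tau$ is the Weil–Petersson measure.

**Theorem 1.3.** *For $\mathbf g\geq2$ and $2-\epsilon_0<Q<2$, one has $Z_{\rm LQG}=+\infty$.*

Thus the convergence theorem of [GRV] is sharp. The transition at $\mathbf c_{\rm M}=1$ takes place at the boundary of moduli space, while the field theory at fixed modulus is analytic there.

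The constant $\epsilon_0$ is not explicit, and we do not reach the whole range $0<Q<2$. The number $9/10$ in (1.1) has no special meaning.

The mechanism can be seen on the hierarchical model [DS, CL]. There the Laplace transform of the chaos is a travelling wave,
$$\tfrac12A''-QA'+2(A^2-A)=0,\qquad A(-\infty)=1,\quad A(+\infty)=0.$$
For $Q<2$ this wave still exists, but it oscillates around $1$ and is no longer a Laplace transform. It is nevertheless positive, so its multiplicative martingale, in the sense of Neveu [Ne], still defines a measure. Its tail corresponds to the real potential $\mu e^{\gamma\varphi}+\bar\mu e^{\bar\gamma\varphi}$, in agreement with the duality $\gamma\leftrightarrow4/\gamma$ of [ZZ].

We construct such a wave for the GFF itself. A packing by discs turns the GFF into a branching process whose types are harmonic functions. In Section 3 we show that the resulting fixed point equation is well posed for functions that may exceed $1$. In Section 4 we show that the solution given by critical GMC is non-degenerate. In Section 5 we continue this solution in $Q$ and prove that it stays positive. The main difficulty there is analyticity, because changing $Q$ changes the Gaussian measure in a singular way. Analyticity then carries conformal invariance from $Q>2$ to $Q<2$ in Section 6. Theorem 1.3 is proved in Section 7.

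## 2. Geometric background

Constants are chosen in the following order.

- The constants $\vartheta,C_0,\Lambda,c_*,\eta$ of this section are absolute.
- We take $0<q\ll\eta$, $m=\lceil4/q\rceil$ and $0<\varepsilon\ll\eta/m$.
- We take $p_-<1<p_1$ with $p_1-p_-\ll\varepsilon$, and put $\beta=2p_-$, $p_+=(1+p_1)/2$.
- The constants $\nu,\bar x,\kappa,\delta_0,\delta$ of Section 3 come next.

The parameter $v=4/Q^2$ ranges over a compact interval $\mathcal V$ centred at $1$, which we shrink finitely many times.

### 2.1. Harmonic functions on the disc

Let $r_{\mathbb D}(z)=1-|z|^2$. Let $d$ be the distance of the metric $|dz|/r_{\mathbb D}$, and let $d\lambda=r_{\mathbb D}^{-2}d^2z$. The *level* of a harmonic function $h$ on $\mathbb D$ is
$$x=x_h=h+2\log r_{\mathbb D},\qquad x^\sharp(z)=\sup_{d(z,z')\leq1/100}x(z').$$
If $\psi\geq0$ is convex and non-decreasing, subharmonicity gives
$$\psi(x^\sharp(z))\leq C\int_{d(z,\cdot)\leq1/10}\psi(x+1)\,d\lambda.\tag{2.1}$$
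Put
$$Y=\int e^{2x}r_{\mathbb D}^{-\varepsilon}d\lambda,\qquad \tilde Y=\int e^{2x}r_{\mathbb D}^{-\varepsilon/2}d\lambda,\qquad Y_\alpha=\int e^{\alpha x}d\lambda,\qquad Y'=\int xe^{2x}d\lambda .$$
Our state space is $\mathcal H=\{h:Y(h)<\infty\}$. By (2.1), $e^{2x^\sharp}\leq Cr_{\mathbb D}^{\varepsilon/2}\tilde Y$, so levels tend to $-\infty$ at the boundary.

**Lemma 2.1.** *There are $\vartheta\in(0,1/200)$ and $C_0$ with the following property. Let $\varrho$ be a measure giving each closed $d$-ball of radius $\vartheta$ at least half of its $\lambda$-measure. Then for all $h\in\mathcal H$ and $t\in\mathbb R$,*
$$\int(x^\sharp-t-C_0)_+^2\,d\lambda\leq C_0\int(x-t)_+^2\,d\varrho .$$

*Proof.* Apply Harnack's inequality to $\sup h-h$ on a ball of radius $1/100$. For $d(z,z')\leq\vartheta$ and $\theta=C\vartheta\leq\frac12$, this gives $x(z)+1\leq(1-\theta)(x(z')+4)+\theta x^\sharp(z)$. Apply $\psi=(\cdot-t-C_0)_+^2$, average over $z'$ with respect to $\varrho$, and use (2.1):
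$$\int\psi(x^\sharp)d\lambda\leq 2C\int\psi(x+4)d\varrho+C\theta\int\psi(x^\sharp)d\lambda.$$
The left side is finite, so the last term can be absorbed. ∎

Fix a maximal $\vartheta$-separated set $\mathcal S\subset\mathbb D$ containing $0$. By (2.1), and Hölder's inequality when $p<1$,
$$\sum_{s\in\mathcal S}r_{\mathbb D}(s)^{-\varepsilon/8}e^{2px^\sharp(s)}\leq C\tilde Y^p,\qquad 1-\tfrac\varepsilon8\leq p\leq2.\tag{2.2}$$

Let $y(h)=e^{-2h(0)}Y(h)$, which is bounded below, and let $\mathcal K_L=\{h(0)\leq L,\ y\leq L\}$. By Harnack's inequality, $\mathcal K_L$ is compact modulo constants for locally uniform convergence. If $Y(h)=1$ and $h(0)\to-\infty$, then $h\to-\infty$ locally uniformly. Hence $\tilde Y/Y\to0$ as $y\to\infty$, and for $0<p<2$
$$\sup_{h\notin\mathcal K_L}\frac{\tilde Y^p}{Y^p+Y^2}\longrightarrow0\qquad(L\to\infty).\tag{2.3}$$

### 2.2. Packings

A *packing* of $\mathbb D$, or of a surface, is a family of disjoint *holes* $H_i=f_i(\mathbb D)$, where each $f_i$ is a holomorphic embedding of $2\mathbb D$. Let $r(z)$ be the conformal radius at $z$ of the hole containing $z$, and let $R_i=r(f_i(0))$. The points of the sets $f_i(\mathcal S)$ are the *sites*. By Koebe's theorem, $r(z')\leq C(r(z)+|z-z'|)$, and distinct sites satisfy $|s-s'|\geq c\,r(s)$.

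A *ceiling* is a positive $\frac12$-Lipschitz function $D$ such that each ball $B(z,t)$ with $t\leq D(z)$ contains a point where $r\geq c_*t$. Each scale then removes a fixed fraction of the remaining area. So the holes have full measure, and there is $\eta\in(0,1)$ such that for $t\leq CD(z)$
$$\int_{B(z,t)}r^{-\eta}+\sum_{s\in B(z,t)}(r(s)\wedge t)^{2-\eta}\leq Ct^{2-\eta}.\tag{2.4}$$

Take $\Lambda=201+4\sqrt{C_0}$. The *standard packing* of $\mathbb D$ is obtained by adding, for $n=1,2,\dots$, a maximal family of discs of radius $2^{-n}$ subject to two conditions. The $2\Lambda$-dilate of each disc lies in $\mathbb D$, and its double meets no disc chosen before. Here $f_i(z)=o_i+R_iz$. We have $r\leq R_i\leq r_{\mathbb D}/\Lambda$ on $H_i$, and each hole has $d$-diameter at most $1/200$. By maximality, $D=1$ is a ceiling. We take $c_*$ much smaller than the square of the constant that works here.

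For a finite set $J$ of points $s$ with radii $r(s)$, let
$$\tau(J)=\sum_{j\geq0}\big(\text{least number of balls of radius }2^{-j}\text{ covering }\{s\in J:r(s)\leq2^{-j}\}\big).$$
For $J\subset\mathcal S$ the radii are $r_{\mathbb D}(s)$. For a set $I$ of holes we use the points $f_i(0)$ with radii $R_i$. We write $\tau_D$ when the radii are $D(s)$.

The function $\tau$ is monotone and subadditive, and $0\leq\tau(\{s\})-\log_2(1/r(s))\leq1$. For sites, $\tau(J)$ is comparable to the size of the tree of dyadic squares leading to $J$. Hence $|J|\leq C\tau(J)$, and at most $C^k$ sets satisfy $\tau(J)\leq k$.

Given a ceiling, enumerate a finite set $J$ of sites by a fixed rule, so that $s_k$ is a point of $J$ farthest from $\{s_1,\dots,s_{k-1}\}$. Let $d_k$ be that distance, with $d_1=\infty$. Set
$$t_k=d_k\wedge D(s_k),\qquad \pi(J)=\prod_k\Big(\frac{r(s_k)}{t_k}\wedge1\Big),\qquad \ell(J)=|J|+\log\frac1{\pi(J)}.$$
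The *roots* are the $s_k$ with $d_k\geq D(s_k)$. They form a set $J_0$.

**Lemma 2.2.** *(i) One has $\tau(J)\leq C\ell(J)+C\tau_D(J_0)$. If $D\geq R_i$ on each $H_i$, then also $\sum_i\tau(f_i^{-1}(J\cap H_i))\leq C\ell(J)$.*

*(ii) For $\kappa$ smaller than an absolute constant, and for each $J_0$,*
$$\sum_{J\text{ with roots }J_0}\kappa^{|J\setminus J_0|}\pi(J)^{2-\eta/2}\leq\prod_{s\in J_0}C\Big(\frac{r(s)}{D(s)}\wedge1\Big)^{2-\eta}.$$

*Proof.* (i) At a dyadic scale $u$, the set $\{s\in J:r(s)\leq u\}$ is covered by the balls $B(s_k,u)$ with $d_k>u\geq r(s_k)/C$. At most $C\ell(J)$ such pairs $(k,u)$ have $u\leq t_k$. In the remaining pairs $s_k$ is a root, $u>D(s_k)$, and the points are $u$-separated. This proves the first claim. For the second, only scales $u\leq R_i\leq D$ occur, and a ball of radius $u$ meets boundedly many holes with $R_i\geq u$.

(ii) Join each non-root to its nearest predecessor. This gives a forest in which edge lengths decrease away from the roots, and edges at a root $s$ have length at most $2D(s)$. Let $G(s,t)$ be the total weight of the trees of height at most $N$ attached to $s$ with edges of length at most $t$. We claim that $G(s,t)\leq2(t/r(s)\vee1)^{\eta/2}$. By induction on $N$, and (2.4) on each dyadic annulus,
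$$\log G(s,t)\leq2\kappa\sum_{0<|s'-s|\leq t}\Big(\frac{r(s')}{|s-s'|}\wedge1\Big)^{2-\eta}\leq C\kappa\Big(1+\log_+\frac t{r(s)}\Big).$$
This proves the claim, and (ii) follows. ∎

## 3. Gaussian free field and Gaussian multiplicative chaos

### 3.1. The fixed point equation

We work with $\sigma=2\varphi/Q$. It has covariance $-v\log|z-z'|+O(1)$ and transforms as $\sigma\circ f+2\log|f'|$. Thus $Q$ enters only through the variance.

Let $X$ be the Dirichlet GFF on $\mathbb D$, with covariance $-\log|z-z'|+O(1)$. It is the sum of independent Dirichlet fields in the holes of the standard packing and an independent field $\bar X$. The latter is harmonic in each hole, with $\operatorname{Var}\bar X(z)=\log(r_{\mathbb D}/r)$. The *children* of $h\in\mathcal H$ are
$$h_i=(h+\sqrt v\bar X)\circ f_i+2\log R_i.$$
Their levels, transported to the holes, form the field $\hat x=h+\sqrt v\bar X+2\log r$. Iterating gives holes $H_a$, radii $R_a$ and descendants $h_a$ indexed by words $a$, and fields $\bar X_n$ at generation $n$. We want to solve
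$$A=\Phi_v(A),\qquad \Phi_v(A)(h)=\mathbb E\prod_iA(h_i).\tag{3.1}$$
The linearization at $B$ is $T_{B,v}f=\sum_i\mathbb E\big[f(h_i)\prod_{j\neq i}B(h_j)\big]$, and we write $T_v$ when $B=1$. We have
$$\mathbb E\big[r^{-2}e^{\alpha\hat x(z)}\big]=r_{\mathbb D}^{-2}e^{\alpha x_h(z)}\,(r/r_{\mathbb D})^{2\alpha-v\alpha^2/2-2}.\tag{3.2}$$
The last exponent vanishes at $\alpha_\pm=2/v\pm\varpi$, where $\varpi=2\sqrt{1-v}/v$. Define
$$E_1(x)=e^{2x/v}\cosh\varpi x,\qquad E_2(x)=e^{2x/v}\frac{\sinh\varpi x}\varpi,\qquad e_j^v(h)=\int E_j(x)1_{x\leq0}\,d\lambda .$$
The $E_j$ are holomorphic in $v$ near $1$ and real for real $v$. They are $O(e^{2p_-x})$ for $x\leq0$ and $O(e^{2p_1x})$ for $x\geq0$.

**Lemma 3.1.** *For $1-\varepsilon/8\leq p\leq2$,*
$$\sum_iR_i^{-\varepsilon/8}\|Y(h_i)\|_{L^{1+4q}}^p\leq C\tilde Y(h)^p.$$
*Moreover $T_v^nY^{p_-}\leq C2^nY^{p_-}$, and $T_v^nY\leq C\Lambda^{-(2-2v)n}Y_2$ when $v\leq1$.*

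*Proof.* Let $P=1+4q$, and let $s\in\mathcal S$ be nearest to $o_i$. By Minkowski's inequality and (3.2),
$$\|Y(h_i)\|_{L^P}\leq Ce^{2x^\sharp(s)}(R_i/r_{\mathbb D}(s))^{4-2vP}.$$
Sum over $i$ using (2.4), and then over $s$ using (2.2).

For small $\delta'\geq0$, the same computation at generation $n$ bounds $\mathbb E\sum_aR_a^{-\delta'}Y(h_a)$ by $C(\sum_iR_i^{2-\delta'-2|v-1|})^nY\leq C2^nY$. Taking $\delta'=2(1-p_-)/p_-$, Hölder's inequality and $\sum_aR_a^2=1$ give the second claim. The third follows from (3.2), since $R_a\leq\Lambda^{-n}r_{\mathbb D}$ on $H_a$. ∎

In particular, $S=\sum_iR_i^{-\varepsilon/8}Y(h_i)^{p_-}$ satisfies $\|S\|_{L^{1+4q}}\leq C\tilde Y^{p_-}$. So if $0\leq B\leq1$, $1-B\leq CY^{p_-}$ and $|f|\leq Y^{p_-}$, then
$$|(T_v-T_{B,v})f|+|\Phi_v(B)-1+T_v(1-B)|\leq C\,\mathbb ES^{1+q}\leq C\tilde Y^{p_-(1+q)}.\tag{3.3}$$

### 3.2. The critical amplitude

Let $\mathcal G=\lim_{t\to0}(\log\frac1t)^{1/2}t^2e^{2X_t}d^2z$ be the critical GMC, where $X_t$ denotes circle averages. We use the following known facts [DRSV1, DRSV2, Pow]. The measure is conformally covariant with $Q=2$. The mass of a compactly contained disc has finite moments of every order $p<1$, including negative orders, and infinite mean.

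By scaling, a ball of radius $t$ in a fixed compact set has $p$-th moment $O(t^{4p-2p^2})$. With (2.4), this shows that $\mathcal G$ is carried by the holes. The Markov property then shows that
$$A_*(h)=\mathbb E\exp\Big(-\mu_*\int_{\mathbb D}e^{2h}d\mathcal G\Big)$$
solves (3.1) for $v=1$. By $1-e^{-t}\leq t^p$, Möbius covariance and (2.2),
$$1-A_*\leq C_p\tilde Y^p\qquad(p_-\leq p<1).$$
Applied to $|e^{2h}-e^{2h'}|$, the same bound shows that $A_*$ is continuous on each $\mathcal K_L$. Clearly $0<A_*<1$.

**Lemma 3.2.** *For $\mu_*$ large and $\nu_0$ small,*
$$A_*(h)\leq\Omega(h):=\exp\Big(-\nu_0\sum_{s\in\mathcal S}x_h(s)_+^2\Big).$$

*Proof.* By Prékopa's theorem applied to regularizations, $h\mapsto\mathbb E\exp(-\int_{\mathbb D/2}e^{2h}d\mathcal G)$ is log-concave. It is also rotation invariant. So for harmonic $h$ it is at most $a(h(0))$, where $a(t)$ is its value at the constant $t$.

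Using two disjoint discs in $\mathbb D/2$, we get $a(t)\leq\mathbb E[a(t+\xi_1)a(t+\xi_2)]$ for fixed Gaussian variables $\xi_1,\xi_2$. Thus $N(k)=\sup_te^{kt}a(t)$ satisfies $N(1)<\infty$ and $N(2k)\leq N(k)^2e^{Ck^2}$ for $k\geq1$. Hence $a(t)\leq e^{-c(t-C)_+^2}$.

Now use disjoint discs of radius $c\,r_{\mathbb D}(s)$ about the points $s\in\mathcal S$, and let $\xi_s$ be the averages of $X$ on their boundaries. For $\mu_*$ large,
$$A_*(h)\leq\mathbb E\exp\Big(-c\sum_s(x(s)+\xi_s)_+^2\Big).$$
By Hardy's inequality, the covariance of $(\xi_s)$ is bounded on $\ell^2$. Conclude by using $t_+^2\geq2ut-u^2$ with $u=c'x(s)_+$ and $c'$ small. ∎

### 3.3. Stability

For $Q<2$ the solution of (3.1) will exceed $1$, so we need exponential moments for the number of children of moderate level. These come from the decay at high levels, through the following Peierls-type estimate.

For a site $s$ put $w_s=1\wedge e^{\beta\hat x^\sharp(s)}$, where $\sharp$ is taken inside the hole, and put $w_J=\prod_{s\in J}w_s$. For $J\subset\mathcal S$, define $w_J(h)$ in the same way from $x_h$. A site $s'$ is an *ancestor* of $s$ if $r(s')>r(s)$ and $|s-s'|\leq\Lambda_1r(s')$, where $\Lambda_1$ is a large absolute constant. The set ${\rm an}(J)$ of ancestors of points of $J$ has at most $C\tau(J)$ elements.

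**Lemma 3.3.** *Consider a packing of $\mathbb D$ or of a closed surface, a ceiling $D$, and $\hat x=b+\sqrt v\bar X+2\log r$ with $b$ deterministic. On a surface, $D$ is assumed small enough for the metric to be nearly flat at that scale. Let $\Xi_J$ be either*
$$\text{(I)}\ \ \exp\Big(-\nu'\int(\hat x-\bar x)_+^2r^{-2}\Big)\qquad\text{or}\qquad\text{(II)}\ \ \exp\Big(-\nu'\sum_{s\in{\rm an}(J)}\hat x(s)_+^2\Big).$$

*(a) If $b$ oscillates by at most $10$ on each $B(z,D(z))$, then $\mathbb E[w_J\Xi_J]\leq C^{|J|}\pi(J)^{2-\eta/8}$.*

*(b) For the standard packing, with $D=\frac12{\rm dist}(\cdot,\partial\mathbb D)$, $b=h\in\mathcal H$ and case* (I)*, the same bound holds with an extra factor $w_{J_0'}(h)$. Here $J_0'\subset\mathcal S$ is obtained by moving each root to the nearest point of $\mathcal S$.*

*The constant $C$ depends only on $\nu'$ and $\bar x$.*

The proof is given in Section 3.4. In (b), distinct roots lie in distinct holes and give distinct points of $\mathcal S$.

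We now define the weights
$$W(h)=\int(x^\sharp-\bar x)_+^2d\lambda,\qquad \mathsf Z_{\kappa,t}(h)=\sum_{J\subset\mathcal S\text{ finite}}\kappa^{|J|}e^{t\tau(J)}w_J(h),$$
$$\rho=e^{-\nu W}\mathsf Z_{\kappa,\varepsilon/16},\qquad \rho_p=(Y^p+Y^2)\rho,\qquad \hat\rho=e^{-\nu W/2}(\mathsf Z_{15\kappa,4\varepsilon}-1).$$
Let $\mathcal B^p$ be the Banach space of measurable functions on $\mathcal H$ with $\|f\|_p=\sup|f|/\rho_p<\infty$. By (2.2), $\rho\asymp1$ on sets where $\tilde Y$ is bounded. We take $\nu\leq\nu_0/C_0$ and $\bar x\geq C_0$, so that by Lemma 2.1
$$\Omega\leq\exp\Big(-\nu\int(x^\sharp-C_0)_+^2d\lambda\Big)\leq\rho.\tag{3.4}$$

Write $\mathsf Z=\mathsf Z_{\kappa,\varepsilon}$. Since $W\geq c(\sup x-\bar x)_+^2$, we have $Y^{p_-}\leq Ce^{\nu W/6}(\mathsf Z-1)$. Since $w_s\leq1$ and $\tau$ is monotone, $\mathsf Z^4\leq\mathsf Z_{15\kappa,4\varepsilon}$. Finally, $\Omega=1$ when $Y$ is small. These facts give
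$$\rho_p\leq C\hat\rho,\qquad \rho_p\leq CY^p(\Omega+\hat\rho)\qquad(p_-\leq p\leq p_1).\tag{3.5}$$

For a finite set $I$ of holes, put $\Omega^I=\prod_{j\notin I}\Omega(h_j)$ and
$$\mathfrak G=\sum_I\delta_0^{|I|}e^{\delta_0\tau(I)}\,\Omega^I\prod_{i\in I}\hat\rho(h_i).$$

**Proposition 3.4.** *For suitable $\nu,\bar x,\kappa,\delta_0$, one has $\|\mathfrak G\|_{L^m}\leq\rho(h)$ for all $h\in\mathcal H$ and $v\in\mathcal V$.*

*Proof.* Let $\nu_1=\nu\Lambda^2/8$ and $\Theta=\exp(-\nu_1\int(\hat x-C_0)_+^2d\lambda)$. Let $\Xi$ be as in (I), with $\nu'=\nu/4$. We use (3.4), the bound $r\leq r_{\mathbb D}/\Lambda$, and, on the holes of $I$, the inequality $(t-\bar x)_+^2\geq\frac12(t-C_0)_+^2-\bar x^2$. This gives
$$\mathfrak G\leq\Theta\,\Xi\,\Sigma,\qquad \Sigma=\sum_I(C\delta_0)^{|I|}e^{\delta_0\tau(I)}\prod_{i\in I}(\mathsf Z_{15\kappa,4\varepsilon}(h_i)-1).$$

We first bound $\Theta$. By (2.4), there is $\lambda_0>0$ such that $\lambda$ restricted to $E=\{r\geq\lambda_0r_{\mathbb D}\}$ satisfies the hypothesis of Lemma 2.1. Put
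$$t=C_0-2\log\lambda_0,\qquad \bar x=t+C_0,\qquad u=(x_h-t)_+1_E.$$
Then $(\hat x-C_0)_+^2\geq u^2+2u\sqrt v\bar X$. By Hardy's inequality, $\operatorname{Var}\int u\bar Xd\lambda\leq C\int u^2d\lambda$. So for $\nu$ small, Lemma 2.1 gives
$$\|\Theta\|_{L^{2m}}\leq\exp\Big(-\frac{\nu_1}2\int u^2d\lambda\Big)\leq e^{-\nu W(h)}.$$

Next, expand $\Sigma^{2m}$ and group the terms by the union $J$ of their sets of sites. Each root carries a factor $C\delta_0$, because the roots lie in distinct holes. By Lemma 2.2(i) and the choice of $\varepsilon$,
$$\Sigma^{2m}\leq\sum_J(C\kappa)^{|J|}(C\delta_0)^{|J_0|}e^{C\delta_0\tau_D(J_0)}\pi(J)^{-\eta/4}w_J.\tag{3.6}$$
Apply Lemma 3.3(b), then Lemma 2.2(ii) with $\kappa$ small, and sum over the positions of the roots with (2.4). The result is $\mathbb E[\Xi\Sigma^{2m}]\leq\mathsf Z_{C\delta_0,C\delta_0}(h)$. For $\delta_0$ small this is at most $\mathsf Z_{\kappa,\varepsilon/16}(h)$. The Cauchy–Schwarz inequality concludes the proof. ∎

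**Corollary 3.5.** *For some $\delta>0$ and all $p\in[p_-,p_1]$, the random variable*
$$\sum_iR_i^{-\delta}\rho_p(h_i)\Omega^{\{i\}}+\sum_{|I|\geq2}\delta^{|I|}e^{\delta\tau(I)}\Omega^I\prod_{i\in I}\rho_{p_-}(h_i)$$
*has $L^{1+q}$ norm at most $C\tilde Y(h)^p\rho(h)$.*

*Proof.* By (3.5), the first sum is at most $C\mathfrak G\sum_iR_i^{-\delta}Y(h_i)^p$. The second is at most $\mathfrak G$. Using the second bound in (3.5) on two holes of $I$, it is also at most $CS^2\mathfrak G$. Hence it is at most $C(1\wedge S)^{1+q}\mathfrak G$. Apply Hölder's inequality, Lemma 3.1 and $p_-(1+q)\geq p_1$. ∎

Let $0\leq B\leq\Omega$, and let $U$ be small in $\mathcal B^{p_-}$. The corollary shows that the expansion
$$\Phi_v(B+U)=\Phi_v(B)+T_{B,v}U+\sum_{|I|\geq2}\mathbb E\Big[\prod_{i\in I}U(h_i)\prod_{j\notin I}B(h_j)\Big]\tag{3.7}$$
converges, and that its last sum converges normally in $\mathcal B^{p_1}$.

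**Lemma 3.6.** *Suppose also that $1-B\leq CY^{p_-}$. For $z\in H_i$ set*
$$\Gamma_z=r^{-2}\,\mathbb E\Big[E_j(\hat x(z))1_{\hat x(z)\leq0}\,\Omega(h_i)\prod_{l\neq i}B(h_l)\Big]-r_{\mathbb D}^{-2}E_j(x_h(z))1_{x_h(z)\leq0}\,\Omega(h).$$
*Then $(T_{B,v}-1)(\Omega e_j^v)=\int\Gamma_z\,d^2z$, and $\int r^{-\delta}|\Gamma_z|\,d^2z\leq C\rho_{p_1}$.*

*Proof.* Corollary 3.5, (2.2) and (2.4) bound the two terms separately by $C\rho_{p_-}$. This suffices unless $Y(h)$ is small. In that case $x_h<0$ and $\Omega(h)=1$, so by (3.2) the second term equals $r^{-2}\mathbb E[E_j(\hat x(z))]$. Therefore
$$|\Gamma_z|\leq Cr^{-2}\,\mathbb E\big[e^{2p_1\hat x(z)}+e^{\beta\hat x(z)}(1\wedge S)\big],$$
and Lemma 3.1 applies. ∎

### 3.4. Proof of Lemma 3.3

Write $n=|J|$ and $r_k=r(s_k)$. Since $|s_k-s_l|\geq t_k\wedge t_l$, the following holds:

(∗) A ball of radius $u$ contains boundedly many points $s_k$ with $t_k\geq u/C$.

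Call $k$ *long* if $t_k\geq10r_k$ in case (I), or $t_k\geq\Lambda_1r_k$ in case (II). For the other $k$ we use $w_{s_k}\leq1$. For long $k$, (2.1) bounds $w_{s_k}$ by $C$ times an average of $e^{\beta\hat x(z_k)}$ over points $z_k$ near $s_k$. Fix these points, and let $m_k$ be the uniform measure on the circle of radius $r_k/20$ about $z_k$. We compensate the charge at $z_k$ by a probability measure $n_k$ on $B(z_k,Ct_k)$ with density at most $Ct_k^{-2}$.

In case (I), let $n_k$ be uniform on the part of $B(z_k,t_k/2)$ inside the domain. By (∗), the density $f$ of $\beta\sum n_k$ is at most $Cr^{-2}$, so $\int f^2r^2\leq Cn$. Completing the square gives
$$\Xi_J\leq C^n\exp\Big(-\beta\sum_k\int\hat x\,dn_k\Big).\tag{3.8}$$
In case (II), the ceiling provides an ancestor of $s_k$ within distance $t_k$, with radius comparable to $t_k$. Let $n_k$ be uniform on a disc of radius $ct_k$ about this ancestor. By (∗), each ancestor is used boundedly often, so (3.8) holds again.

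In both cases $\int\log r\,dn_k\geq\log t_k-C$, by (2.4). Also $b(z_k)-\int b\,dn_k$ is bounded in (a), and it vanishes in (b) by the mean value property. So the Gaussian variable $\sum_k(\hat x(z_k)-\int\hat x\,dn_k)$ has mean at most $2\sum_k\log(r_k/t_k)+Cn$.

In (b) every root is long. For a root with $x_h(z_k)<0$, we omit $n_k$ from (3.8) and place it outside $\mathbb D$, where $X=0$. This adds $x_h(z_k)$ to the bound on the mean, and produces the factor $w_{J_0'}(h)$.

It remains to bound the variance. The measure $m_k-n_k$ is the divergence of a vector field $V_k$ supported in $B(z_k,Ct_k)$, with
$$|V_k(z)|\leq\frac{1_{|z-z_k|>r_k/20}}{2\pi|z-z_k|}+\frac C{t_k}.$$
To construct it, take a tapered radial field and correct its bounded remaining divergence. Then
$$\operatorname{Var}\bar X\Big(\sum(m_k-n_k)\Big)\leq\operatorname{Var}X\Big(\sum(m_k-n_k)\Big)\leq2\pi\int\Big|\sum V_k\Big|^2.$$
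Each diagonal term is at most $\log(t_k/r_k)+C$. For $t_l\leq t_k$, the cross term is at most $Ct_l/|s_k-s_l|$, and it vanishes unless $|s_k-s_l|\leq Ct_k$. For fixed $l$, (∗) leaves boundedly many $k$ at each dyadic distance. So the cross terms total $O(n)$.

Since $2\beta-v\beta^2/2\geq2-\eta/8$, the lemma follows. ∎

## 4. The linearized equation at $Q=2$

Write $T=T_1$, $T_{*,v}=T_{A_*,v}$ and $T_*=T_{*,1}$.

### 4.1. Compactness

A bounded subset of $\mathcal B^p$ is *regular* if two conditions hold uniformly over its elements $f$:

- $\sup_{\mathcal K_L^c}|f|/\rho_p\to0$ as $L\to\infty$;
- $e^{-2ph(0)}f(h)$ is uniformly continuous on each $\mathcal K_L$.

By the Arzelà–Ascoli theorem, a set that is regular in $\mathcal B^{p_-}$ and bounded in $\mathcal B^{p'}$ is regular and precompact in $\mathcal B^p$ for $p_-\leq p<p'$. The functions $A_*-\Omega$ and $\Omega e_j^1$ are regular in $\mathcal B^{p_-}$, and they belong to $\mathcal B^p$ for every $p<1$.

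A *sampling operator* is specified by a number $L$, finitely many functions $\mathfrak h_j$ harmonic near $\overline{\mathbb D}$ with $\mathfrak h_j(0)=0$, and disjoint *cells* defined by finitely many point values. It is given by
$$Pf(h)=\Omega(h)\,\frac f\Omega\big(h(0)+\mathfrak h_j\big)\quad\text{if }h(0)\leq L\text{ and }h-h(0)\text{ is in the $j$-th cell},$$
and $Pf(h)=0$ otherwise.

**Lemma 4.1.** *Let $p\in[p_-,p_1]$.*

*(i) The set $\{T_{*,v}f:\|f\|_p\leq1,\ v\in\mathcal V\}$ is regular. So is $\{Tf:|f|\leq Y^p\}$, after restriction to $\{Y\leq1\}$.*

*(ii) As $v\to1$, $T_{*,v}\to T_*$ uniformly on regular sets, and $\|\Phi_v(A_*)-A_*\|_{p_-}\to0$.*

*(iii) On a regular set, the identity is a uniform limit of sampling operators.*

*Proof.* In (i) and (ii), smallness outside $\mathcal K_L$ follows from (2.3) and the bounds of Section 3. On $\mathcal K_L$, the variables
$$e^{-2ph(0)}\sum_if(h_i)\prod_{j\neq i}A_*(h_j)$$
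are bounded in $L^{1+q}$, hence uniformly integrable. Thanks to the negative powers of $R_i$ in our bounds, they are uniformly close in probability to the same expressions restricted to finitely many holes. By the Cameron–Martin theorem, the joint law of finitely many children is uniformly continuous in $h$ for the total variation distance. This gives (i), and the argument for $T$ is the same.

For (ii), use the same $\bar X$ for all $v$. Finitely many children lie in some $\mathcal K_{L'}$ with high probability, and there they depend continuously on $v$.

For (iii), choose $L$ so that the set is small outside $\mathcal K_L$. Dilations $h(tz)$, $t<1$, do not increase $y$. So the functions harmonic near $\overline{\mathbb D}$ are dense in $\{y\leq L,\ h(0)=0\}$, and we choose the $\mathfrak h_j$ in this set. Then $|Pf|\leq C_Ly^{-p}\rho_p$ however fine the cells are, which is small for $y>L'$ if $L'$ is large. Finally, choose cells that cover $\{y\leq L\}$ and have small diameter within $\{y\leq L'\}$. ∎

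### 4.2. The free operator

Let $\mathcal L^p$ be the space of functions with $\sup|f|/Y^p<\infty$.

**Lemma 4.2.** *If $p_-$ and $p_1$ are close enough to $1$, the following hold.*

*(i) $1-T$ is invertible on $\mathcal L^p$ for $p\in[p_-,p_1]\setminus\{1\}$.*

*(ii) If $f\in\mathcal L^{p_-}$ and $(1-T)f\in\mathcal L^p$ with $p\in(1,p_1]$, then $f=c_1Y_2+c_2Y'+O(Y^p)$.*

*(iii) For $t<1$ near $1$, there are $\alpha\in(\beta,2)$ and $f_t\in\mathcal L^{\alpha/2}\setminus\{0\}$ with $tTf_t=f_t$ and $f_t(h+c)=e^{\alpha c}f_t(h)$.*

*Proof.* Write $h=\hat h+\xi$, where $\xi=\frac12\log Y(h)$. Let $\mathcal E$ be the space of bounded measurable functions on $\{Y=1\}$.

Split off from $X$ its component along a bump function that is constant on $H_i$. This gives $h_i=h_i'+N_i$, where $N_i$ is a Gaussian constant independent of $h_i'$, with a density $\mathsf n$ that does not depend on $i$. So $T$ is a convolution in $\xi$, with operator-valued kernel
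$$k(s)\phi(\hat h)=\sum_i\mathbb E\big[\mathsf n(s-\xi(h_i'))\,\phi(\hat h_i')\big].$$
This kernel is smooth in $s$. By Lemma 3.1, it is $O(e^{-2ps})$ for $p\in[1-\varepsilon/8,1+q]$. Its transform $\hat T(\alpha)=\int k(s)e^{\alpha s}ds$ is therefore holomorphic in a strip around $\operatorname{Re}\alpha=2$, and
$$|\hat T(\alpha)\phi|\leq e^{-c(\operatorname{Im}\alpha)^2}\hat T(\operatorname{Re}\alpha)|\phi|.\tag{4.1}$$

By (3.2), $TY_2=Y_2$ and $TY'=Y'$. So $\phi\mapsto Y_2^{-1}\hat T(2)(Y_2\phi)$ is a Markov kernel. Since $TY\leq CY_2$, from any state it reaches a set $\{Y\leq LY_2\}$ in one step with probability at least $\frac12$. On this set $y$ is bounded. So the transition laws from any two of its points have a common part of mass bounded below, by the Cameron–Martin theorem for one fixed child. Doeblin's argument shows that $1$ is a simple isolated eigenvalue of $\hat T(2)$, and that the spectral radius is $1$. This holds on $\mathcal E$ as well, because $\hat T(2)$ maps $\mathcal E$ into $Y_2\mathcal E$.

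Let $\mathsf m(\alpha)$ be the continuation of this eigenvalue. The identities $Y'(h+c)=e^{2c}(Y'+cY_2)$ and $TY'=Y'$ give $\mathsf m'(2)=0$. Then (4.1) gives $\mathsf m''(2)>0$. This proves (iii).

By (4.1) again, in a thin strip the only pole of $\hat T(1-\hat T)^{-1}$ is a double pole at $\alpha=2$, and this function has Gaussian decay in $\operatorname{Im}\alpha$. Let $g_p$ be its inverse transform along $\operatorname{Re}\alpha=2p$. Then $1+T+g_p*T$ inverts $1-T$ on $\mathcal L^p$, which proves (i).

Shifting the contour, the inverses for $p_-$ and $p>1$ differ by a residue $e^{2\xi}(\phi_1+\xi\phi_2)$ that is fixed by $T$. Since the eigenvalue is simple, this residue is a combination of $Y_2$ and $Y'$. This proves (ii). ∎

By (3.3), part (ii) applies to $1-A_*$. Hence
$$A_*=\Omega\,(1+c_1^*e_1^1+c_2^*e_2^1)+R_*,\qquad R_*\in\mathcal B^{p_1}.\tag{4.2}$$
Here $c_2^*>0$, because $A_*\leq1$ and the critical chaos has infinite mean.

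### 4.3. Non-degeneracy

Let $0\leq B\leq\Omega$. For $L$ large, the operator $N=1_{\mathcal K_L^c}T_{B,v}$ has norm at most $\frac14$ on $\mathcal B^p$. Decomposing according to the first and last visits to $\mathcal K_L$ gives
$$T_{B,v}^n=N^n+\sum_{a+b+c=n-1}N^a\,(1_{\mathcal K_L}T_{B,v}^b1_{\mathcal K_L})\,T_{B,v}N^c.$$
On $\mathcal K_L$ we have $\rho_p\asymp Y^p$. So Lemma 3.1 yields, uniformly in $B$,
$$\|T_{B,v}^n\|_{\mathcal B^{p_-}}\leq C2^n,\qquad \|T_*^n\|_{\mathcal B^1}\leq C.\tag{4.3}$$

**Proposition 4.3.** *For $p\in(1,p_1]$, the map $\mathsf L(c,R)=(T_*-1)(c\,\Omega e_1^1+R)$ is an isomorphism from $\mathbb C\times\mathcal B^p$ onto $\mathcal B^p$.*

*Proof.* We study $1-tT_*$ on $\mathcal B^{p_-}$, for $t\leq1$ near $1$.

*The index is at least one.* Let $\chi=1_{Y\leq1}$ and $G_t=(1-tT)^{-1}$ on $\mathcal L^{p_-}$. Then
$$(1-tT_*)(\chi G_t\chi+1-\chi)=1+t\mathcal R_t,$$
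where
$$\mathcal R_t=\big[\chi T(1-\chi)+\chi(T-T_*)\chi-(1-\chi)T_*\chi\big]G_t\chi-T_*(1-\chi).$$
By (3.3) and Lemma 4.1, $\mathcal R_t$ maps into $\mathcal B^{p_1}$ and is compact on $\mathcal B^{p_-}$. So $1-tT_*$ is semi-Fredholm, and its index does not depend on $t$.

For $t<1$, (4.3) shows that $1-tT_*$ is invertible on $\mathcal B^1$. It is therefore onto on $\mathcal B^{p_-}$. Moreover $(1-tT_*)(\chi f_t)\in\mathcal B^1$, while $\chi f_t\notin\mathcal B^1$, so its kernel is nonzero. The index is thus at least $1$.

*The kernel has dimension at most one.* Let $f\in\mathcal B^{p_-}$ with $(1-T_*)f\in\mathcal B^p$. By (3.3), Lemma 4.2(ii) applies to $\chi f$, and this defines coefficients $c_1(f)$ and $c_2(f)$.

Suppose that $T_*f=f$ and $c_2(f)=0$. Then $|f|\leq CY_2$ on $\mathcal K_L$. Since $f=\sum_aN^a1_{\mathcal K_L}f$ and $TY_2=Y_2$, the same bound holds everywhere. Hence $|f|\leq CT_*^nY_2$ for all $n$. By Girsanov's theorem,
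$$T_*^nY_2(h)=\int e^{2x_h(z)}\,\mathbb E\exp\Big(-\mu_*\int_{\mathbb D\setminus H_n(z)}e^{2h+4G(z,\cdot)}d\mathcal G\Big)d\lambda(z),$$
where $G$ is the covariance of $X$, and $H_n(z)$ is the hole of generation $n$ containing $z$.

The inner integral tends to infinity almost surely. This is the Seiberg bound at $\alpha=Q$. To see it, move $z$ to $0$. The $k$-th exponential annulus contributes at least $\xi_k\exp(2\min_{[k,k+1]}B)$, where $B$ is the Brownian motion of circle averages. The $\xi_k$ are independent of $B$, and the variables $1/\xi_k$ are tight. Since $B\geq0$ on infinitely many of the intervals $[k,k+1]$, the sum diverges. So $f=0$.

Consequently $1-T_*$ is onto, and its kernel is spanned by one function with $c_2\neq0$. Every element of $\mathcal B^p$ therefore has exactly one preimage with $c_2=0$. This is the claim. ∎

## 5. The disc amplitude near $Q=2$

### 5.1. Analytic dependence on the variance

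By Lemma 4.1(iii), $A_*$ is approximated arbitrarily well in the norm of $\mathcal B^{p_-}$ by functions $A_0=\Omega a_0$ of the following kind. The factor $a_0$ takes values in $[0,1]$, depends on finitely many point values of $h$, and equals $1$ when $h(0)$ is sufficiently negative. Fix such an $A_0$ for now.

Let $\mathcal O$ be a complex neighbourhood of $\mathcal V$. Let $\mathfrak T$ be a finite set of words closed under prefixes. Its *leaves* are the children of its elements that are not in $\mathfrak T$; if $\mathfrak T$ is empty, the only leaf is the empty word. An *elementary family* has the form
$$u_v(h)=\mathbb E\Big[F(v,\xi_1,\dots,\xi_n)\prod_{a\in\mathfrak L}\Omega(h_a)\prod_{\text{other leaves}}A_0(h_a)\Big].$$
Here $\mathfrak L$ is a finite set of leaves. Each $\xi_l$ is an affine function of $h$ plus $\sqrt v$ times a linear functional of $X$. The function $F$ is measurable, bounded by $1$, and holomorphic in $v\in\mathcal O$. The *size* of the family is
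$$1+n+|\mathfrak L|+\sum_{a\in\mathfrak T}\big(1+\tau(\{i:ai\in\mathfrak T\})\big).$$

**Lemma 5.1.** *If $\mathcal O$ is small enough, the following holds for each $\mathfrak h$ harmonic near $\overline{\mathbb D}$. For every elementary family of size $k$ and every $c\in\mathbb R$, the function $v\mapsto u_v(c+\mathfrak h)$ extends holomorphically to $\mathcal O$, with modulus at most $e^{C_1k}$. The constant $C_1$ depends only on $\mathfrak h$ and $A_0$.*

*Proof.* The holes of the leaves form a packing. We claim that
$$D(z)=c'\min\big(t_0,\ \min_{a\in\mathfrak T}(R_a+|z-o_a|)\big)$$
is a ceiling for it, where $o_a$ is the centre of $H_a$. Indeed, if $H_a$ with $a\in\mathfrak T$ meets $B(z,t)$ and $t\leq D(z)$, then $R_a\geq10t$. So the ball lies in the parent of $H_a$. Start from the smallest $H_a$, $a\in\mathfrak T$, containing the ball, or from $\mathbb D$ if there is none. Two applications of the porosity of the standard packing then reach a leaf.

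Choose $t_0$ so that $\mathfrak h$ oscillates by at most $1$ at that scale. Counting scale by scale gives $\int D^{-2}+\tau_D(J_0)\leq Ck$ for every $J_0$. By Lemmas 3.3(a) and 2.2, there is $\delta_1>0$, independent of $k$ and $\mathfrak h$, such that
$$\sum_J\delta_1^{|J|}e^{\delta_1\tau(J)}\,\mathbb E\Big[w_J\exp\Big(-\nu_0\sum_{s\in{\rm an}(J)}\hat x(s)_+^2\Big)\Big]\leq e^{Ck}.\tag{5.1}$$
This holds for real $v$ in a neighbourhood of $\mathcal V$.

Write the product over the leaves as $\prod_s\omega_s$, attaching each factor $a_0$ to the central site of its hole. Each $\omega_s$ depends on boundedly many Gaussian variables, and
$$0\leq\omega_s\leq e^{-\nu_0\hat x(s)_+^2},\qquad 1-\omega_s\leq Cw_s.$$
Given $X$, let the sites *fail* independently, with probabilities $1-\omega_s$. Let $\mathcal N$ be the number of failing sites with no failing ancestor, and set
$$G(\zeta)=\mathbb E\big[(1-\zeta)^{\mathcal N}\,\big|\,X\big]=\sum_{J\cap{\rm an}(J)=\emptyset}(-\zeta)^{|J|}\prod_{s\in J}(1-\omega_s)\prod_{s\in{\rm an}(J)}\omega_s.$$
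Then $G(1)=\prod_s\omega_s$, and $|G(\zeta)|\leq G(-\delta_2)$ on the disc $|1-\zeta|<1+\delta_2$.

Freeze the first argument of $F$, and put $\mathsf g(\zeta,v)=\mathbb E[F\,G(\zeta)]$. For small $\delta_2$ and real $v$, (5.1) shows that $\mathsf g$ is holomorphic in this disc and bounded by $e^{Ck}$.

The term of index $J$ is a Gaussian integral of dimension $N\leq k+C\tau(J)$. For complex $v$, the modulus of the Gaussian density is $(|v|/\operatorname{Re}v)^{N/2}$ times the density of variance $|v|^2/\operatorname{Re}v$. So (5.1) also shows that $\mathsf g$ is holomorphic and bounded by $e^{Ck}$ for $|\zeta|<\delta_2$ and $v$ in a fixed complex neighbourhood of $\mathcal V$.

We combine these two domains by Bernstein's argument for separately analytic functions. Map the disc $|1-\zeta|<1+\delta_2$ conformally to $\mathbb D$, fixing $0$, and expand $\mathsf g$ in the new variable. The $n$-th coefficient is at most $e^{Ck}$ for real $v$, and at most $e^{Ck}C^n$ for complex $v$. By the two-constants theorem, it is at most $e^{Ck}(1+\delta_3)^n$ on a neighbourhood $\mathcal O$ of $\mathcal V$, where $\delta_3>0$ is as small as we wish. Hence the series converges at the image of $\zeta=1$.

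All bounds are uniform and holomorphic in the frozen argument, which can now be set equal to $v$. ∎

A *mixture* is an integral of elementary families of size at most $k$ against a complex measure of total variation $\mathsf M$. For a mixture $u$, put $|u|=\sup_{v\in\mathcal V}\|u_v\|_p$. For $\theta\in(0,1)$, define the *cost* of $u$ as
$$|u|^{1-\theta}(|u|+\mathsf M)^\theta e^{\theta C_1k}.$$
Let $[\![u]\!]_\theta$ be the infimum of the total cost over all decompositions of a family $u$ into a series of mixtures. This is a complete norm, and it dominates $|u|$. We call $u$ *tame* if $[\![u]\!]_\theta<\infty$ for some $\theta$. Scalars are treated in the same way, with bounded holomorphic functions on $\mathcal O$ as the mixtures.

Increasing $C_1$ can be compensated by decreasing $\theta$, so tameness does not depend on $C_1$. Grouping the first terms of the series shows that $[\![u]\!]_\theta\to|u|$ as $\theta\to0$ when $u$ is tame.

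The same device applies to a family of multilinear maps $N=\sum_{j\geq1}N_j$. Suppose that $N_j$ has norm $a_j\leq Ce^{-cj}$. Suppose also that it increases the total size of its arguments by at most $Cj$, and multiplies the product of their masses by at most $e^{Cj}$. We then call $N$ *tame*, and
$$[\![N]\!]_\theta\leq\sum_ja_j^{1-\theta}e^{C'\theta j},\qquad \limsup_{\theta\to0}[\![N]\!]_\theta\leq\sup_v\|N_v\|.\tag{5.2}$$

Take $B=A_0$ in (3.7), and group the terms according to $j=\tau(I)$. There are at most $C^j$ terms in each group, and they have $|I|\leq Cj$. So Corollary 3.5 shows that the homogeneous parts of (3.7) are tame. Moreover, for small $\theta$ the series converges on a ball for $[\![\cdot]\!]_\theta$, with a radius and a bound that do not depend on $A_0$.

Grouping by $\lfloor\log(1/r_{\mathbb D})\rfloor$ shows that $\Omega e_j^v$ is tame in $\mathcal B^{p_-}$. Grouping by $\lfloor\log(1/r)\rfloor$ in Lemma 3.6 shows that $(T_{A_0,v}-1)(\Omega e_j^v)$ is tame in $\mathcal B^{p_1}$. Finally, $\Phi_v(A_0)-A_0$ is a mixture. It lies in $\mathcal B^{p_1}$, because $1-A_0\leq CY^{p_1}$.

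### 5.2. Solving the equation

**Proposition 5.2.** *For suitable $A_0$ and $\mathcal V$, equation (3.1) has real solutions*
$$A_v=\Omega\,(1+c_1(v)e_1^v+c_2^*e_2^v)+R_v,\qquad v\in\mathcal V,\tag{5.3}$$
*with $A_1=A_*$ and with $A_v-A_0$ tame in $\mathcal B^{p_-}$. The quantities $\|A_0-A_*\|_{p_-}$, $|c_1(v)-c_1^*|$ and $\|R_v-R_*\|_{p_+}$ can be made as small as we wish.*

*Proof.* For $A=\Omega(1+ce_1^v+c_2^*e_2^v)+R$, let $\mathcal F_v(c,R)=\Phi_v(A)-A$. By Section 5.1, this is a convergent series of tame maps with values in $\mathcal B^{p_+}$.

The functions $\mathcal F_v(c_1^*,R_*)$ are bounded in $\mathcal B^{p_1}$. By Lemma 4.1(ii), they tend to $0$ in $\mathcal B^{p_-}$ as $v\to1$. Hence they tend to $0$ in $\mathcal B^{p_+}$. Near $(c_1^*,R_*)$ and $v=1$, the derivative of $\mathcal F_v$ is close in norm to
$$\mathsf L_v(c,R)=(T_{*,v}-1)(c\,\Omega e_1^v+R).$$

The operators $\mathsf L_v$ need not be norm continuous in $v$. Following Anselone's treatment of collectively compact operators [An], set
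$$\mathsf S_vf=(0,-f)+\mathsf L^{-1}T_{*,v}f,\qquad\text{so that}\qquad \mathsf L_v\mathsf S_v=1+(\mathsf L_v-\mathsf L)\mathsf L^{-1}T_{*,v}.$$
If $(c,R)=\mathsf L^{-1}T_{*,v}f$, then $R=T_*R+c\,\mathsf L(1,0)-T_{*,v}f$. For $\|f\|_{p_+}\leq1$, these $R$ form a regular set. Also $\mathsf L_v(1,0)\to\mathsf L(1,0)$ in $\mathcal B^{p_+}$, by the same interpolation as above. Hence $\mathsf L_v\mathsf S_v\to1$ in norm.

We now replace $\mathsf S_v$ by an operator that preserves tameness. Partition $\mathcal H$ into the blocks $\{e^{-j-1}<Y\leq e^{-j}\}$, $j\geq1$, and the block $\{Y>e^{-1}\}$. The operator $\mathsf L^{-1}$ is bounded, consistently, for exponents on both sides of $p_+$. So its part connecting blocks more than $N$ apart has norm $O(e^{-cN})$; here the scalar component is counted with the block $\{Y>e^{-1}\}$. The remaining part, $\mathsf S^{(N)}$, is also bounded for the weight $(1+Y^2)\rho$. Put
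$$\tilde{\mathsf S}_vf=(0,-f)+P'\mathsf S^{(N)}P\,T_{A_0,v}f,$$
where $P$ and $P'$ are sampling operators, and $P'$ leaves the scalar component unchanged. Choosing $P'$, $N$, $P$ and $A_0$ in this order makes $\tilde{\mathsf S}_v$ uniformly as close to $\mathsf S_v$ as we wish.

Take $C_1$ from Lemma 5.1, for the sample functions of $P$. If $u$ is a mixture of size $k$ and mass $\mathsf M$, then $Pu_v$ is holomorphic on $\mathcal O$ and bounded by $C\mathsf Me^{C_1k}\Omega$. So $P'\mathsf S^{(N)}Pu$ is a mixture of bounded size and of mass at most $C\mathsf Me^{C_1k}$. Thus the second bound in (5.2) holds for $\tilde{\mathsf S}$.

Choose a sampling operator $P''$ with $P''R_*$ close to $R_*$, and shrink $\mathcal V$. Consider the map
$$f\longmapsto f-\mathcal F\big((c_1^*,P''R_*)+\tilde{\mathsf S}f\big).$$
Its constant and linear terms are small for $|\cdot|$. By (5.2), they are small for $[\![\cdot]\!]_\theta$ once $\theta$ is small. The higher order terms are bounded uniformly. So the map contracts a small ball, and its fixed point gives (5.3). The iteration preserves real families.

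Finally $A_1=A_*$, because $\mathsf L$ is invertible and so the zero of $\mathcal F_1$ is locally unique. ∎

### 5.3. Positivity

**Proposition 5.3.** *One has $A_v>0$ on $\mathcal H$ for all $v\in\mathcal V$. For $v<1$ there is $\mu>0$ such that*
$$A_v(h)=\mathbb E\exp\Big(-\mu\int e^{\alpha_-h}d\mathcal G^\gamma\Big),$$
*where $\gamma=\alpha_-\sqrt v=Q-\sqrt{Q^2-4}$ and $\mathcal G^\gamma=\lim_{t\to0}t^{\gamma^2/2}e^{\gamma X_t}d^2z$.*

*Proof.* Write $A=A_v$. By Corollary 3.5 and (2.3), there is a fixed $L$ such that $1_{\mathcal K_L^c}T_{|A|,v}$ has norm at most $\frac12$ on $\mathcal B^{p_-}$. This gives a maximum principle: if $f\in\mathcal B^{p_-}$ satisfies $0\leq f\leq T_{|A|,v}f$ and vanishes on $\mathcal K_L$, then $f=0$.

Apply it to the negative part $f=A_-\leq|A-A_*|$. A product is negative only if one of its factors is, so $f\leq T_{|A|,v}f$. On $\mathcal K_L$, the function $A_*$ is bounded below and $A$ is uniformly close to it, so $f=0$ there. Hence $A\geq0$.

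With positive probability $S$ is as small as we wish, as one sees by a Cameron–Martin shift on a large compact set. On that event the product in (3.1) is positive. So $A>0$.

Now let $v<1$, and take $f=(A-1)_+$. Again $f\leq T_{A,v}f$. For $x\leq-C$ we have $c_1E_1+c_2^*E_2\leq-e^{2x/v}$, because $\varpi$ is real and small and $c_2^*>0$. Since $R_v=O(Y^{p_+})$, it follows that $A<1$ on $\mathcal K_L\cap\{h(0)\leq-C'\}$. On the rest of $\mathcal K_L$ we have $A_*\leq1-c$. The maximum principle gives $A\leq1$.

Thus $\prod_{|a|=n}A(h_a)$ is a bounded martingale. By Lemma 3.1, $\sum_{|a|=n}Y(h_a)\to0$ in $L^1$. For small $Y$, (5.3) reads
$$1-A=\mu Y_{\alpha_-}+O_v(Y),\qquad \mu=\frac{c_2^*}{2\varpi}-\frac{c_1}2>0.$$
The sum $\sum_{|a|=n}Y_{\alpha_-}(h_a)$ is the conditional expectation of $\int e^{\alpha_-h}d\mathcal G^\gamma$ given generation $n$, and it converges to that integral. So the martingale converges to $\exp(-\mu\int e^{\alpha_-h}d\mathcal G^\gamma)$. Take expectations. ∎

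### 5.4. The field in the disc

Weight the law of the children of $h$ by $\prod_iA_v(h_i)/A_v(h)$. This defines a branching Markov chain, with law $\mathbb P_h$. For each $n$, the law of $\bar X_n$ under $\mathbb P_h$ is absolutely continuous with respect to its Gaussian law. For a bounded real function $u$ on $\mathbb D$, let $\|u\|$ be its sup norm and put $u^a=R_a^2\,u\circ f_a$.

**Proposition 5.4.** *Under $\mathbb P_h$, the variables $\sqrt v\bar X_n(u)$ converge in probability, and the limits define a random distribution $\sigma-h$. Put*
$$B^u(h)=A_v(h)\,e^{v\operatorname{Var}X(u)/2}\,\mathbb E_h\,e^{i(\sigma-h)(u)}.$$
*Then $(B^u-A_v)/\|u\|$ is tame in $\mathcal B^{p_-}$, uniformly over all $u$ with $\|u\|$ small. Moreover $B^u-A_0$ is tame for every $u$.*

*Proof.* Let $\mathcal E_u=\exp(i\sqrt v\bar X(u)+\frac v2\operatorname{Var}\bar X(u))$. The analogues of $B^u$ at generation $n$ satisfy
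$$B_0^u=A_v,\qquad B_{n+1}^u=\mathbb E\Big[\mathcal E_u\prod_iB_n^{u^i}(h_i)\Big].$$
We regard this as an iteration for $\mathsf D^u=(B^u-A_v)/\|u\|$ on $0<\|u\|\leq\delta_4$. Norms, sizes and masses are now taken uniformly in $u$.

Split $(\mathcal E_u-1)/\|u\|$ according to $j=1+\lfloor|\bar X(u)|/\|u\|\rfloor$. The $j$-th piece is bounded by $e^{Cj}$ on $\mathcal O$, and it is supported on an event of probability $O(e^{-cj^2})$. The bounds of Corollary 3.5 hold in $L^{1+q}$, so inserting this factor in (3.7) preserves tameness. For the term $I=\emptyset$, we first use $\mathbb E\mathcal E_u=1$ to subtract $\Omega(h)$ from the product.

The iteration is therefore the sum of a bounded constant term, the linear map
$$\mathsf D\longmapsto\sum_i\frac{\|u^i\|}{\|u\|}\,\mathbb E\Big[\mathsf D^{u^i}(h_i)\prod_{j\neq i}A_0(h_j)\Big],$$
and a remainder. On bounded sets, the remainder has a small Lipschitz constant if $\delta_4$ and $A_v-A_0$ are small. By (4.3), the $n$-th power of the linear map has norm at most $C(2\Lambda^{-2})^n$. So for small $\theta$, the iteration is a contraction for a norm equivalent to $[\![\cdot]\!]_\theta$. Hence the $B_n^u$ converge to a limit with the stated tameness, and $|B_n^u-A_v|\leq C\|u\|\rho_{p_-}$.

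For general $u$, apply the recursion finitely many times. At each step only finitely many holes receive an input that is not small. The recursion is affine in each input, so these holes only change the constants.

Finally, for $n$ large, the conditional characteristic function of $\sqrt v(\bar X_{n+k}-\bar X_n)(u)$ given generation $n$ differs from $1$ by at most
$$C\sum_{|a|=n}\Big(\|u^a\|^2+\|u^a\|\frac{\rho_{p_-}(h_a)}{A_v(h_a)}\Big).$$
The $\mathbb P_h$-mean of this sum is at most $C_u\Lambda^{-2n}\big(1+T_{A_v,v}^n\rho_{p_-}(h)/A_v(h)\big)$. This tends to $0$ geometrically, by (4.3) and because $T_{A_v,v}$ is close to $T_{A_0,v}$. So the variables converge in probability. The limit is linear in $u$ and continuous in probability, hence it defines a random distribution by Minlos' theorem. ∎

## 6. Liouville quantum field theory with fixed modulus

### 6.1. The path integral

Let $a_j=2\alpha_j/Q$, so that $|a_j|\leq\frac95$ and $\mathsf s=\sum_ja_j-2\chi(M)>0$. Choose a first hole $H_1=f(\mathbb D)$, with $f$ as in Theorem 1.1(4). Let $D=t_0\wedge\frac12{\rm dist}(\cdot,\{z_j\})$, with $t_0$ small. Complete $H_1$ to a packing by the rule of Section 2.2, using coordinate discs of radius at most $D/\Lambda$. Then $D$ is a ceiling. Below the scale $t_0$, all geometric constants are absolute. The finitely many larger scales and sites only affect prefactors.

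Let $\mathbf F_Q$ be the path integral of [GRV] with $\mu=0$. This is the measure $dc\otimes\mathbb P$ for $\varphi=c+X$, weighted by
$$\Big(\frac{\det{}'\Delta_g}{{\rm Vol}_g(M)}\Big)^{-1/2}e^{-\frac Q{4\pi}\int K_g\varphi\,{\rm dv}_g}\prod_j\lim_{t\to0}t^{\alpha_j^2/2}e^{\alpha_j\varphi_t(z_j)}.$$
Since $dc$ is translation invariant, we may normalize the GFF $X$ to have mean zero on $\partial H_1$. Let $G$ be its covariance. By Girsanov's theorem, under $\mathbf F_Q$
$$\sigma=c+b+\sqrt vX,\qquad b=\sum_ja_jG(\cdot,z_j)-\frac1{2\pi}\int G(\cdot,z)K_g(z){\rm dv}_g(z),$$
where $(c,X)$ has law $\mathsf C(v)e^{\mathsf sc/v}dc\otimes\mathbb P$, and $\mathsf C(v)>0$ is analytic.

Write $f_i^*g=e^{\omega_i}|dz|^2$. The functions $h_i=(c+b+\sqrt v\bar X)\circ f_i+\omega_i$ are harmonic, and their levels form the field $\hat x=c+b+\sqrt v\bar X+2\log r$. The sum $\sum_iY(h_i)^{p_-}$ is almost surely finite. Away from the $z_j$ this follows from the proof of Lemma 3.1. On the $k$-th exponential annulus about $z_j$, the same estimate holds with an extra factor $\exp\beta(\sqrt vB_k-k/5)$, where $B$ is a Brownian motion.

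We *define* $\Pi_Q^{\mathbf z,\alpha}$ in two steps. First, weight the $\mathbf F_Q$-law of $(c,\bar X)$ by $\prod_iA_v(h_i)$. Then fill the holes independently, using the laws $\mathbb P_{h_i}$. This is a nonzero positive measure.

**Lemma 6.1.** *On $M$, the variable $\mathfrak G$, with the same $\delta_0$, satisfies $\|\mathfrak G\|_{L^m}\leq Ce^{-c_+^2/C}$. Lemma 5.1 holds on $M$ with the bound $e^{C(k+c_+)}$. The constants $C$ may depend on $M$, $g$, the packing and the insertions.*

*Proof.* Both proofs reduce to a sum over $J$, namely (3.6) or (5.1), to which Lemma 3.3(a) applies. If there are no insertions, then $\tau_D(J_0)$ and the sum over the roots are controlled as in Lemma 5.1.

With insertions, let $s^j$ be the site of $J$ nearest to $z_j$ in a fixed small ball about $z_j$, if there is one. Let $u_j$ be its distance to $z_j$. The roots in the annuli about $z_j$ contribute an extra factor $u_j^{-\delta'}$. Here $\delta'$ can be made small, independently of $M$, by the choice of $\kappa$, $\delta_0$ and $\delta_1$. On the other hand, since $a_j\leq\frac95$,
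$$\mathbb E\,w_J\leq\mathbb E\prod_je^{\hat x^\sharp(s^j)/10}\leq Ce^{Cc_+}\prod_ju_j^{1/100}.$$
Take the geometric mean of this bound and that of Lemma 3.3(a), with weights $\eta/16$ and $1-\eta/16$. The exponent of $\pi(J)$ stays at least $2-\eta/4$, which is enough for Lemma 2.2(ii). We also gain the factor $\prod_ju_j^{\eta/1600}$, so the sums over the dyadic values of the $u_j$ converge.

For the decay in $c$, replace $\Theta$ in the proof of Proposition 3.4 by $e^{-\nu W(h_1)/4}$. Its $L^{2m}$ norm is $O(e^{-c_+^2/C})$. ∎

### 6.2. Proof of Theorems 1.1 and 1.2

*Finiteness.* We have $\prod_iA_v(h_i)\leq\mathfrak G$. Since $\mathsf s>0$, Lemma 6.1 shows that the total mass is finite.

*Analyticity.* For $u\in C^\infty(M)$, put $u^i=e^{\omega_i}u\circ f_i$. Then
$$\Pi_Q^{\mathbf z,\alpha}(g,e^{i\sigma(u)})=\mathsf C(v)\int e^{\mathsf sc/v+i(c+b)(u)-v\operatorname{Var}X(u)/2}\;\mathbb E\Big[\mathcal E_u\prod_iB^{u^i}(h_i)\Big]dc .$$
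Expand around $A_0$ as in (3.7), and insert the decompositions of Proposition 5.4. All but finitely many inputs are small. By Lemma 6.1, the expectation is a series $\sum_l\phi_l(v,c)$ of functions holomorphic in $v$, with
$$|\phi_l|\leq a_le^{-c_+^2/C}\ \text{ on }\mathcal V,\qquad |\phi_l|\leq b_le^{Cc_+}\ \text{ on a complex neighbourhood of }\mathcal V.$$
Here $a_l\leq b_l$, and $\sum_la_l^{1-\theta}b_l^\theta<\infty$ for some $\theta>0$, which may depend on $M$ and $u$. By the two-constants theorem, the series and its integral in $c$ converge normally on a smaller complex neighbourhood of $\mathcal V$. This proves (2), on an interval that does not depend on $M$.

*The case $Q\geq2$.* By Proposition 5.3 and the identity $A_1=A_*$, the product of the $A_v(h_a)$ over a generation is the conditional expectation of $e^{-\mu\mathcal G_g^\gamma(M)}$, where $\mathcal G_g^\gamma$ is the chaos of $\varphi$. This proves (1).

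*Covariance.* By (1) and (2), the characteristic functional of $\Pi_Q^{\mathbf z,\alpha}$ is the analytic continuation of that of the Liouville measure. So it does not depend on the packing. The identities in (3) hold for $Q>2$ by [DKRV, DRV, GRV]. Both sides are analytic when $F=e^{i\varphi(u)/Q}$. This proves (3).

*Markov property.* Since the packing is arbitrary, we may take $H_1=f(\mathbb D)$. Given $(c,\bar X)$ and the fields in the other holes, the field in $H_1$ has law $\mathbb P_{h_1}$. It remains to see that $h_1$ is determined by the field outside $\overline{H_1}$.

Take test functions $u_t$ supported in $f(\{1+t<|z|<1+2t\})$, with $\|u_t\|=O(1/t)$, that approximate a smooth density on $\partial H_1$. By absolute continuity, $(c+b+\sqrt v\bar X)(u_t)$ converges in measure to the corresponding boundary pairing. The holes meeting the support of $u_t$ have $R_i=O(t)$. Therefore $\sup_i\|u_t^i\|\to0$ and $\sum_i\|u_t^i\|^2\to0$. Also $\sum_i\rho_{p_-}(h_i)/A_v(h_i)<\infty$ almost everywhere. So the bound on characteristic functions in the proof of Proposition 5.4 shows that the remaining part of $\sigma(u_t)$ tends to $0$ in measure. This proves (4).

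*The DOZZ formula.* For $Q>2$, the main theorem of [KRV], transported to the round metric by the conformal anomaly, gives the formula of Theorem 1.2 multiplied by $\mathsf n(Q)^{2Q-\bar\alpha}$, where
$$\mathsf n(Q)^\gamma=\pi\mu\,\frac{\Gamma(\gamma^2/4)}{\Gamma(1-\gamma^2/4)}\Big(\frac\gamma2\Big)^{2-\gamma^2/2}.$$
Here we used $\Upsilon_Q'(0)=\Upsilon_Q(\gamma/2)$.

Under (1.1), the arguments $\alpha_j$, $\frac{\bar\alpha}2-Q$ and $\frac{\bar\alpha}2-\alpha_j$ lie in $(0,Q)$. Also $(\frac Q2-\frac\gamma2)^2=\frac14(Q^2-4)$. So all the factors $\Upsilon_Q$ are positive and analytic in $Q$ across $2$. By (2), $\log\mathsf n(Q)$ therefore extends analytically to the whole interval.

We now replace $A_v(h)$ by $A_v(h-\frac2Q\log\mathsf n(Q))$. This translates the field and multiplies the measure by an analytic factor, so (1)–(4) are preserved. For $Q>2$ it changes $\mu$ so that $\mathsf n=1$. With this normalization, Theorem 1.2 holds for $Q>2$, and hence for $|Q-2|<\epsilon_0$ by analyticity. ∎

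## 7. Liouville quantum gravity

### 7.1. Proof of Theorem 1.3

Consider hyperbolic metrics $g$ with one non-separating geodesic of length $\ell\to0$, the other Fenchel–Nielsen lengths staying in a compact set. We first show that
$$\Pi_Q(g,1)\geq(\det{}'\Delta_g)^{-1/2}\exp(-C\ell^{-2/3}).\tag{7.1}$$

Use a packing whose ceiling is a small multiple of the injectivity radius. The collar has modulus $O(1/\ell)$. So $M$ is covered by $O(1/\ell)$ balls $U_k$ at the scale of the ceiling, with bounded overlap and uniformly bounded geometry after rescaling.

Normalize $X$ to have mean zero on $M$. Then $\sigma=c+\sqrt vX$, and the density of $c$ is a constant times $(\det'\Delta_g)^{-1/2}e^{-2\chi(M)c/v}$. Let $\xi_k$ be the mean of $X$ on $U_k$. A unit flow along a chain of balls, as in Section 3.4, gives $\operatorname{Var}\xi_k\leq C/\ell$. Inside $U_k$, a radial flow gives $\operatorname{Var}(\bar X(z)-\xi_k)\leq\log(D/r)+C$. So the proof of Lemma 3.1 yields
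$$\sum_iY(h_i)^{p_-}\leq\sum_ke^{\beta(c+\sqrt v\xi_k)}S_k,\qquad \mathbb ES_k\leq C.$$

With probability at least $\frac12$, we have $\max_k|\xi_k|\leq\ell^{-2/3}$ and $\sum_kS_k\leq C/\ell$. On this event, $\prod_iA_v(h_i)\geq\frac12$ for all $c\leq-3\ell^{-2/3}$. The weight is *positive*, so we may discard all other configurations. This proves (7.1).

For this degeneration, Wolpert's estimates [Wo], recalled in [GRV, Section 2.3], read
$$\det(P_g^*P_g)^{1/2}\geq c\,\ell^{-3}e^{-\pi^2/(3\ell)},\qquad \det{}'\Delta_g\leq C\ell^{-1}e^{-\pi^2/(3\ell)}.$$
The integrand of (1.2) is therefore at least
$$\exp\Big(\frac{\pi^2(\mathbf c_{\rm M}-1)}{6\ell}-C\ell^{-2/3}\Big).$$
Near this boundary, the Weil–Petersson measure is $\ell\,d\ell\,d\theta$ times a fixed measure in the other coordinates. Since $\mathbf c_{\rm M}>1$, the integral diverges. ∎

### 7.2. Larger central charges

The positivity argument of Section 5.3 is not tied to $Q=2$, but we have proved non-degeneracy only at that point. The hierarchical wave and the DOZZ expression both remain positive for every $Q\in(0,2)$. This suggests the following statement, which we do not prove.

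**Conjecture.** *Theorems 1.1 and 1.2 hold for all $Q\in(0,2)$, that is, for all $\mathbf c_{\rm M}\in(1,25)$.*
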